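\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\tree}{\mathfrak{T}}
\newcommand{\LE}{\mathrm{LE}}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\theoremstyle{definition}
\newtheorem{Rmk}[Theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Loop erasure without cut times]{Loop-erased Markov chains without cut times and root growth with re-grafting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\T_t$ be the tree formed by the last exits of a Markov chain from the states it has visited by time $t$. We show that for every transient chain the limit of these trees is connected. Thus deleting finitely many initial steps changes only a finite part of the loop erasure, which answers a question of Lyons, Peres, and Schramm. We then show that for a large family of finite chains the rescaled process $(\T_t)_{t\ge0}$, known as the Aldous--Broder chain, converges to the root growth with re-grafting process of Evans, Pitman, and Winter. No reversibility or symmetry is required. The family includes all doubly stochastic chains on $N$ states with uniform mixing time $o(N^{1/4})$, as well as random walk on the four-dimensional torus. Both results come from a rearrangement of the excursions of a path from its loop erasure.
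\end{abstract}
\maketitle

\section{Introduction}

The last-exit tree of a path records all of its loop erasures at once. Given $\omega=(\omega_0,\dots,\omega_t)$, draw an arrow from each visited vertex $x\ne\omega_t$ to the vertex that follows the last visit to $x$. The arrows form a tree $\T(\omega)$ directed towards the root $\omega_t$. The route from $\omega_0$ to the root is the chronological loop erasure $\LE(\omega)$, and the route from $\omega_u$ is $\LE(\omega[u,t])$. Here $\omega[u,t]$ denotes both a segment of the path and its set of vertices. We write $|\gamma|$ for the number of steps of a path $\gamma$. For an infinite path that visits each vertex finitely often, the same rule defines the last-exit forest. For a Markov chain $X$, we put
$$\T_t=\T(X[0,t]),\qquad Y_t=|\LE(X[0,t])|.$$

Loop-erased random walk was introduced by Lawler \cite{law80}, and Pemantle \cite{pem} and Wilson \cite{wil} related it to uniform spanning trees. The process $(\T_t)$ is the Aldous--Broder chain \cite{ald,at,bro}. Evans, Pitman, and Winter \cite{epw} found its scaling limit on the complete graph, a process of real trees called root growth with re-grafting. In that limit $Y_t$ becomes the Rayleigh process. Building on work of Peres and Revelle \cite{pr}, Schweinsberg \cite{sch08} proved Pitman's conjecture that $(Y_t)$ has the same limit on high-dimensional vertex-transitive graphs and on the four-dimensional torus. Angtuncio Hern\'andez, Berzunza Ojeda, and Winter \cite{abw} recently proved convergence of the whole tree-valued process for a class of regular graphs. They assume that two walks from the same vertex have a bounded expected number of intersections up to the mixing time, which excludes dimension four. For the limit of the spanning tree itself, see \cite{ans,pr,sch09}.

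A basic difficulty in this subject is that $\LE(X[0,t])$ and $\LE(X[u,t])$ might run side by side for a long time without meeting. The usual remedy is to find a cut time, at which the past and the future of the walk are disjoint, since both loop erasures must pass through it. Local cut times are used in this way in \cite{abw,sch08}. Transient random walks on $\Z^d$ have infinitely many cut times \cite{jp}, as do many other chains \cite{hh}, but some transient chains have only finitely many \cite{bgs,jlp}. In the last question of \cite[Section 6]{lps}, Lyons, Peres, and Schramm asked whether $\LE(X[0,\infty))$ and $\LE(X[1,\infty))$ nevertheless agree eventually for every transient chain. As far as we know, the question has remained open. Our first theorem answers it.

\begin{Theo}\label{transient}
Let $X$ be a Markov chain on a countable set which almost surely visits each state finitely often. Then its last-exit forest is almost surely connected. In particular, almost surely, for every $u$ the paths $\LE(X[0,\infty))$ and $\LE(X[u,\infty))$ coincide after a finite initial segment is removed from each.
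\end{Theo}

We turn to finite chains. For each $n$, let $P_n$ be an irreducible aperiodic transition matrix on a set of $N_n$ states, with stationary distribution $\pi_n$. We usually omit the index $n$. The uniform mixing time is
$$\tau=\min\Big\{t\ge1:\ \max_{x,y}\Big|\frac{P^t(x,y)}{\pi(y)}-1\Big|\le\frac12\Big\}.$$
Let $S_1,S_2,S_3$ be independent copies of the set $X[0,\tau-1]$, with $X_0\sim\pi$, and define
$$p_2=P(S_1\text{ meets }S_2),\qquad p_3=P(S_1\text{ meets both }S_2\text{ and }S_3),\qquad T=\frac{\tau}{\sqrt{p_2}}.$$
Thus $T$ is the time scale on which the chain returns to parts of its range that it left long before. Let $\ell$ be a median of $Y_{\lfloor T\rfloor}$ when $X_0\sim\pi$. We will use two conditions as $n\to\infty$:
\begin{equation}\label{H1}
p_3=o(p_2^{3/2}),
\end{equation}
\begin{equation}\label{H2}
\tau=o(\ell).
\end{equation}
The first says that triple intersections are rare on the time scale $T$. The second says that the growth of the tree during one mixing time is negligible.

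To describe the limit, let $\Pi$ be a set of pairs $(x,y)$ with $0<x<y$, having distinct coordinates and finitely many points in each bounded region. Build a real tree $\tree(t,\Pi)$ from the interval $[0,t]$ as follows. For each $(x,y)\in\Pi$ with $y\le t$, cut the interval at $x$, and glue the endpoint $x$ of the left-hand piece to the point $y$. The root is the point $t$. When $\Pi$ is a Poisson process of unit intensity on $\{0<x<y\}$, the process $\mathcal R(t)=\tree(t,\Pi)$ is root growth with re-grafting started from a single point \cite{epw}. Its root grows at unit speed. At rate one per unit length, a point is selected and the subtree above it is moved to the root. The distance $R(t)$ from the point $0$ to the root is the Rayleigh process.

\begin{Theo}\label{main}
Suppose that \eqref{H1} and \eqref{H2} hold. There are constants $a_n$ and $b_n$, with $a_n/T_n$ and $b_n/\ell_n$ bounded away from zero and infinity, such that for any initial states
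$$\big(b_n^{-1}\T_{\lfloor a_nt\rfloor},\ t\ge0\big)\to_d\big(\mathcal R(t),\ t\ge0\big)$$
in the Skorohod topology associated with the rooted Gromov--Hausdorff metric. Here $b_n^{-1}\T$ is the tree $\T$ with edges of length $b_n^{-1}$. If $X_0\sim\pi$, then also $(b_n^{-1}Y_{\lfloor a_nt\rfloor},\,t\ge0)\to_d R$.
\end{Theo}

The conditions can often be checked from the mixing time alone. Write $\pi_*=\max_x\pi(x)$, $\|\pi\|_2^2=\sum_x\pi(x)^2$, and
$$B=\sum_{t<2\tau}(t+1)\sum_x\pi(x)P^t(x,x).$$

\begin{Cor}\label{cases}
Conditions \eqref{H1} and \eqref{H2} hold in each of the following cases.

\smallskip\noindent{\bf Case 1}: $\tau^2\pi_*=o(\|\pi\|_2)$. This holds if $\pi_*=O(1/N)$ and $\tau=o(N^{1/4})$.

\smallskip\noindent{\bf Case 2}: The chains are reversible, $\pi_*=O(1/N)$, and $\tau^2B=o(N)$.

\smallskip\noindent{\bf Case 3}: $X$ is the lazy random walk on the torus $\Z_n^4$. Here $a_n$ has order $n^2(\log n)^{1/2}$ and $b_n$ has order $n^2(\log n)^{1/6}$.
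\end{Cor}

\begin{Rmk}
Case 2 contains the graphs of \cite{abw} and the high-dimensional graphs of \cite{pr,sch08}. Case 1 covers irregular expanders of bounded degree and their Eulerian directed analogues. It also covers, with high probability, the giant component of a supercritical Erd\H os--R\'enyi graph of constant mean degree, whose mixing time is polylogarithmic \cite{bkw,fr}.
\end{Rmk}

\begin{Rmk}
If the $X_t$ are independent, then $\tau=1$ and \eqref{H1} is equivalent to $\pi_*=o(\|\pi\|_2)$. This is the condition of Camarri and Pitman \cite{cp} for the first repeat to have a Rayleigh limit. We do not claim that \eqref{H1} and \eqref{H2} are necessary in general.
\end{Rmk}

Both theorems rest on a coupling which we construct in section \ref{couplesec}. It shows that two branches of the last-exit tree are unlikely to run side by side unless the chain is likely to make a long loop. Theorem \ref{transient} follows quickly. In section \ref{rgrgsec} we use the coupling in place of cut times to prove Theorem \ref{main}. The division of the path into nearly independent blocks there follows \cite{abw,pr,sch08}. Corollary \ref{cases} is proved in section \ref{casesec}.

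\section{Rearranging the excursions from the loop erasure}\label{couplesec}

For a path $\omega=(\omega_0,\dots,\omega_t)$ and $s\le t$, let
$$\varrho_\omega(s)=\max\{v\le t:\ \omega_v\in\omega[0,s]\}.$$
After time $\varrho_\omega(s)$, the path never returns to its first $s$ steps.

The construction uses the correspondence between Eulerian trails and trees behind the BEST theorem \cite{best}. Hu, Lyons, and Tang \cite{hlt} also apply that theorem to last-exit trees. The freedom to change the order in which stacks of arrows are used is familiar from \cite{df,wil}, and another rearrangement of loops appears in \cite[Lemma 7.2.1]{law91}.

\subsection{Eulerian trails}

Let $G$ be a finite directed multigraph with labelled edges and no isolated vertices. Self-loops are allowed. Suppose $G$ has an Eulerian trail from $o$ to $\rho$, that is, a path using each edge exactly once. A \emph{stack} at a vertex is an ordering of its outgoing edges. A trail determines a stack at each vertex, namely the order in which it uses these edges. The BEST correspondence states that this is a bijection from the Eulerian trails from $o$ to $\rho$ onto the systems of stacks whose last edges, at the vertices other than $\rho$, form a tree directed towards $\rho$. That tree is the last-exit tree of the trail.

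\begin{Lemma}\label{bijection}
There is a bijection $\Psi$ of the Eulerian trails from $o$ to $\rho$ which preserves the loop erasure and has the following property. For every trail $\omega$ and every $s$, the smallest subtree of $\T(\Psi\omega)$ containing $\omega[0,s]$ has all its vertices in $\omega[0,\varrho_\omega(\varrho_\omega(s))]$.
\end{Lemma}

\begin{proof}
Fix a self-avoiding path $\eta=(\eta_0,\dots,\eta_k)$ from $o$ to $\rho$, including its edge labels. Let $A$ be its vertex set, and let $\Omega$ be the set of trails with loop erasure $\eta$. We define $\Psi$ on $\Omega$, which we may assume is nonempty. Let $G'$ be $G$ with the edges of $\eta$ removed. In $G'$, every vertex has equal in-degree and out-degree.

Let $\mathcal A$ be the set of all systems of stacks of $G'$ at the vertices of $A$. Let $\mathcal B$ be the set of systems of stacks at the vertices outside $A$ whose last edges form a forest directed towards $A$. The BEST correspondence identifies $\Omega$ with $\mathcal A\times\mathcal B$.

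An \emph{excursion} is a trail in $G'$ which starts in $A$ and stops on its first return to $A$. Let $\mathcal D$ be the set of partitions of the edges of $G'$ into excursions. Fix an ordering of the edges of $G'$ that start in $A$, in which the edges from $\eta_j$ come \emph{before} those from $\eta_i$ whenever $j>i$. Given $D\in\mathcal D$, list its excursions according to their first edges. Let $\beta(D)$ be the system of stacks outside $A$ that records the order in which the edges occur in this list. Positions in the list increase along last edges, so $\beta(D)\in\mathcal B$.

We claim that $\beta:\mathcal D\to\mathcal B$ is a bijection. Given stacks in $\mathcal B$, send a particle along each edge that starts in $A$, in the chosen order. Move it along the first unused edge of each stack it meets, until it returns to $A$. Because the degrees are balanced, no particle gets stuck, and every edge ending in $A$ is used. If the last edge at a vertex $x\notin A$ is used, then all edges leaving $x$ are used, and hence so are all edges entering $x$. By induction on the distance from $A$ in the forest of last edges, every edge is used. This procedure therefore inverts $\beta$.

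A trail $\omega\in\Omega$ determines its stacks $a(\omega)\in\mathcal A$. By removing the edges of $\eta$ and cutting at the visits to $A$, it also determines a partition $D(\omega)\in\mathcal D$. The pair $(a(\omega),D(\omega))$ determines $\omega$. Define $\Psi\omega\in\Omega$ to be the trail corresponding to
$$\big(a(\omega),\beta(D(\omega))\big)\in\mathcal A\times\mathcal B.$$
Then $\Psi$ is an injective map of a finite set to itself, so it is a bijection.

Now let $y\in\omega[0,s]$, and let $z$ be the first vertex of $A$ on the route from $y$ to the root in $\T(\Psi\omega)$. We claim that the route from $y$ to $z$ lies in $\omega[0,\varrho_\omega(s)]$. This is clear if $y\in A$. Otherwise, $y$ lies on an excursion which $\omega$ begins before time $s$, say from $\eta_j$. The route from $y$ uses only this excursion and excursions later in the list. All of these start from vertices $\eta_i$ with $i\le j$.

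In $\omega$, an excursion from $\eta_i$ ends no later than the last visit to $\eta_i$. For $i<k$ this is because the last exit from $\eta_i$ is an edge of $\eta$, and for $i=k$ it is trivial. The last visit to $\eta_i$ is no later than the last visit to $\eta_j$, which is at most $\varrho_\omega(s)$ because $\eta_j\in\omega[0,s]$. This proves the claim.

Finally, $\omega$ last visits each vertex of $\eta$ between $o$ and $z$ no later than it last visits $z$, and this is at most $\varrho_\omega(\varrho_\omega(s))$. Hence the whole path in $\T(\Psi\omega)$ between $o$ and $y$ lies in the required set.
\end{proof}

\subsection{Coupling two copies of the chain}

\begin{Prop}\label{coupling}
Let $X[0,t]$ be a segment of a Markov chain on a countable set, possibly conditioned on its endpoints. It can be coupled with a path $X'[0,t]$ of the same law so that the following hold.
\begin{itemize}
\item The two paths have the same endpoints, the same loop erasure, and the same number of steps from $x$ to $y$ for all $x$ and $y$.
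\item For every $s\le t$, the smallest subtree of $\T(X[0,t])$ containing $X'[0,s]$ has all its vertices in $X'[0,\varrho_{X'}(\varrho_{X'}(s))]$.
\end{itemize}
\end{Prop}

\begin{proof}
Sample $X'$, and let $G$ be the multigraph with one edge for each of its steps. Paths with the same initial state and the same multigraph have the same final state and the same probability. So if we assign labels to parallel edges uniformly at random, then given $G$ and the initial state, $X'$ is a uniform Eulerian trail. The same is true of $X=\Psi X'$, and Lemma \ref{bijection} gives the result.
\end{proof}

\subsection{Transient chains}

\begin{proof}[Proof of Theorem \ref{transient}]
Define $\varrho(s)=\max\{v:X_v\in X[0,s]\}$ using the infinite path. It is almost surely finite, and it is at least the corresponding quantity for any finite segment. Fix a state $y$, and let $\sigma$ be the time of the first visit to $y$. On $\{\sigma\le t\}$, let $d_t$ be the distance between $X_0$ and $y$ in $\T_t$. The two paths in Proposition \ref{coupling} visit the same states, so for every integer $L$,
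$$P(\sigma\le t,\ d_t>L)\le P\big(\sigma<\infty,\ \varrho(\varrho(\sigma))>L\big).$$

For all large $t$, the first $L$ arrows from $X_0$ and from $y$ are the same in $\T_t$ as in the last-exit forest. So if $X_0$ and $y$ lie in different components of the forest, then $d_t>L$ for all large $t$. By Fatou's lemma, the probability that $y$ is visited and lies in a different component from $X_0$ is at most the right-hand side above. Let $L\to\infty$, and take the union over $y$. The last assertion follows because $\LE(X[u,\infty))$ is the path of arrows starting at $X_u$.
\end{proof}

The question in \cite{lps} arose from an attempt to compare the invariant $\sigma$-fields of a chain and of its loop erasure. We obtain the following comparison.

\begin{Cor}
Let $X$ be transient from every initial state, and let $\mathcal E$ be a shift-invariant measurable set of infinite paths. Then $\{\LE(X[0,\infty))\in\mathcal E\}$ agrees almost surely with a shift-invariant event for $X$. If the chain has no nonconstant bounded harmonic functions, this event has probability zero or one.
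\end{Cor}

\begin{proof}
By Theorem \ref{transient}, the events $E_u=\{\LE(X[u,\infty))\in\mathcal E\}$ agree almost surely, and $\limsup_uE_u$ is shift-invariant. The function $h(x)=P_x(E_0)$ is therefore harmonic, and $h(X_u)\to{\bf 1}_{E_0}$ almost surely by L\'evy's zero-one law.
\end{proof}

\section{Convergence of the Aldous--Broder chain}\label{rgrgsec}

Throughout this section we assume \eqref{H1}. Until the last step, $X$ is stationary and indexed by $\Z$. The letters $C$ and $c$ denote positive constants that do not depend on $n$, and all estimates are for large $n$. The proof has four steps. We bound intersection probabilities, show that locally all branches merge into one, describe the long loops, and then compare $\T_t$ with the trees $\tree(t,\Pi)$.

\subsection{Bounds on intersection probabilities}

The quantity $\max_{x,y}|P^t(x,y)/\pi(y)-1|$ is nonincreasing and submultiplicative in $t$. Therefore, for $v\ge u+\tau$, the conditional law of $X[v,\infty)$ given $X(-\infty,u]$ has a density $f$ with respect to its unconditional law, and
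\begin{equation}\label{mix}
|f-1|\le2^{-\lfloor(v-u)/\tau\rfloor}.
\end{equation}
Call the sets $W_i=X[i\tau,(i+1)\tau-1]$ \emph{windows}, and put $w=2\tau$. A \emph{long loop} is a pair of times $(u,v)$ with $v-u\ge w$ and $X_u=X_v$. The two times lie in nonadjacent windows, and by \eqref{mix} two such windows meet with probability at most $\frac32p_2$. Hence, for intervals $I$ and $J$ of at least $\tau$ integers each,
\begin{equation}\label{loop}
P(\text{some long loop has one time in }I\text{ and the other in }J)\le C|I||J|/T^2.
\end{equation}

Jensen's inequality gives $p_3\ge p_2^2$, so $p_2^{3/2}/p_3\le T/\tau$. In particular $p_2\to0$. Choose integers $K=K_n\to\infty$ with $K^3\le p_2^{3/2}/p_3$, and set
$$r=\lfloor T/K\rfloor,\qquad g=Kw,\qquad s_0=r-g,\qquad m=\lfloor s_0/\tau\rfloor+1.$$
Then $g/r=O(1/K)$, $m^2p_2\le CK^{-2}$, and $m^3p_3\le CK^{-4}$. Let $Z$ be an independent copy of $X$. For a set $U$, let $\kappa(U)$ be the probability that a given window of $Z$ meets $U$. Define
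$$q=m\,\kappa(X[0,s_0]),\qquad p=P\big(Z[0,s_0]\text{ meets }\LE(X[0,s_0])\big).$$
Given $X$, the probability that $Z[0,s_0]$ meets $X[0,s_0]$ is at most $q$.

\begin{Lemma}\label{intersect}
We have $E[q^2]\le CK^{-4}$ and $cK^{-2}\le p\le CK^{-2}$. For any event $F$ determined by $X$,
\begin{equation}\label{CS}
P\big(F\cap\{Z[0,s_0]\text{ meets }X[0,s_0]\}\big)\le CK^{-2}P(F)^{1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
We have $q\le m\sum_{i=0}^{m-1}\kappa(W_i)$, with $E[\kappa(W_i)]=p_2$ and $E[\kappa(W_i)^2]=p_3$. Use the Cauchy--Schwarz inequality for equal or adjacent windows, and \eqref{mix} for the others. This gives
$$E[q^2]\le m^2\big(3mp_3+\tfrac32m^2p_2^2\big)\le CK^{-4}.$$
The upper bound on $p$ and \eqref{CS} follow by Cauchy--Schwarz.

For the lower bound we use Lemma 1.2 and Remark 1.3 of \cite{lps}. They state that for two independent killed Markov chains with the same transition probabilities, the probability that the second meets the loop erasure of the first is at least $2^{-8}$ times the probability that the two paths meet.

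Fix a small $\delta>0$. Kill $X$ and $Z$ independently with probability $1/(\delta s_0)$ at each step after time $0$, and call their lifetimes $\zeta$ and $\zeta'$. Let $k$ be the number of even-numbered windows in the time interval $[0,\delta s_0]$. Let $J$ count the intersecting pairs of such windows, one from each of the unkilled chains. Then $E[J]=k^2p_2$, and \eqref{mix} gives
$$E[J^2]\le k^2p_2+3k^3p_3+3k^4p_2^2=(1+o(1))E[J].$$
Thus $P(J>0)\ge c\delta^2K^{-2}$, with $c$ independent of $\delta$. Both chains survive until time $\delta s_0$ with probability bounded below. The result of \cite{lps} now shows that $Z[0,\zeta']$ meets $\LE(X[0,\zeta])$ with probability at least $c\delta^2K^{-2}$.

By a union bound over windows, the event $\max\{\zeta,\zeta'\}>s_0$ contributes at most $C\delta e^{-1/\delta}K^{-2}$ to this probability. Fixing $\delta$ small enough, we find a deterministic $t\le s_0$ such that
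$$P\big(Z[0,s_0]\text{ meets }\LE(X[0,t])\big)\ge cK^{-2}.$$
If $X[0,s_0]$ has no long loop, then $\LE(X[0,t])\subset\LE(X[0,s_0])\cup X[t-w,t]$. The probability that $Z[0,s_0]$ meets $X[t-w,t]$ is at most $3mp_2=o(K^{-2})$. By \eqref{loop} and \eqref{CS}, the event that $X[0,s_0]$ has a long loop contributes $O(K^{-3})$. Hence $p\ge cK^{-2}$.
\end{proof}

\subsection{Local merging of branches}

Define a version of the last-exit rule which ignores long loops:
$$\phi(s)=1+\max\{v:\ s\le v<s+w,\ X_v=X_s\}.$$
Then $s<\phi(s)\le s+w$. Let $\Gamma(s)=\{s,\phi(s),\phi(\phi(s)),\dots\}$. Call a time $u$ \emph{regular} if for every $s\le u$, the sets $\Gamma(s)$ and $\Gamma(u)$ agree on $[u+4w,\infty)$. The next lemma replaces the existence of local cut times.

\begin{Lemma}\label{regular}
For every $u$, we have $P(u\text{ is not regular})\le Cp_2$.
\end{Lemma}

\begin{proof}
Let $I=[u,u+4w]$ and $I^+=[u-w,u+5w]$, and define
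$$U_-=X[u-w,u]\cap X[I],\qquad U_+=X[u+4w,u+5w].$$
Condition on the chain outside the interior of $I$, and apply Proposition \ref{coupling} to $X[I]$. Set $X'=X$ outside $I$. Then $X'$ has the same law as $X$, and it gives the same sets $U_-$ and $U_+$. By \eqref{loop}, with probability at least $1-Cp_2$ neither $X$ nor $X'$ has a long loop in $I^+$. We show that $u$ is regular on this event.

As $X'$ has no long loop, $U_-\subset X'[u,u+w]$, and $X'[u,u+3w]$ is disjoint from $U_+$. Also, no vertex is revisited by $X'$ within $I$ after a delay of $w$ or more. By Proposition \ref{coupling}, the smallest subtree $\mathcal S$ of $\T(X[I])$ containing $U_-$ lies in $X'[u,u+3w]$. So $\mathcal S$ avoids $U_+$. Note that $X_u\in U_-$.

As $X$ has no long loop in $I^+$, whenever $v\in[u-w,u+4w]$ and $X_v\in X[I]\setminus U_+$, the time $\phi(v)-1$ is the last visit to $X_v$ in $I$. Thus $\phi$ follows the arrows of $\T(X[I])$ at all vertices of $\mathcal S$.

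Now let $s<u$, and let $s'$ be the last element of $\Gamma(s)$ before $u$. Then $s'\ge u-w$. If $\phi(s')=u$, there is nothing to prove. Otherwise $X_{s'}$ is visited again at time $\phi(s')-1\in I$, so $X_{s'}\in U_-$. The routes from $X_{s'}$ and $X_u$ in $\T(X[I])$ stay in $\mathcal S$ up to and including their first common vertex $z$. Therefore $\Gamma(s)$ and $\Gamma(u)$ both contain the time that follows the last visit to $z$ in $I$. This time is at most $u+4w$.
\end{proof}

Fix a positive integer $A$. Constants may now depend on $A$. By Lemma \ref{regular}, all multiples of $w$ in $[0,AT+w]$ are regular, except with probability at most $Cp_2T/w\le C\sqrt{p_2}\to0$. Call $\Sigma=\Gamma(0)$ the \emph{spine}. On this event,
\begin{equation}\label{merge}
\Gamma(s)\text{ and }\Sigma\text{ agree on }[s+5w,\infty)\qquad\text{for all }s\in[0,AT].
\end{equation}
Let $\nu(t)=\#(\Sigma\cap[0,t])$, and define
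$$\xi_i=\#\big(\Gamma((i-4)w)\cap[iw,(i+1)w)\big),\qquad\mu=E[\xi_0],\qquad\lambda=\max\{\ell,\mu T/w\}.$$

\begin{Lemma}\label{lln}
If $\tau=o(\lambda)$, then $\lambda^{-1}\max_{t\le AT}|\nu(t)-\mu t/w|\to0$ in probability.
\end{Lemma}

\begin{proof}
If $i\ge4$ and $(i-4)w$ is regular, then $\xi_i=\#(\Sigma\cap[iw,(i+1)w))$. So with high probability, $\nu(t)$ is within $Cw$ of $\sum_{0\le i\le t/w}\xi_i$ for all $t\le AT$.

The sequence $(\xi_i)$ is stationary, $0\le\xi_i\le w$, and $\xi_i$ is a function of $X[(i-4)w,(i+2)w]$. The covariance of $\xi_i$ and $\xi_j$ is always at most $w\mu$. When $|i-j|\ge7$, it is at most $2^{6-|i-j|}\mu^2$ by \eqref{mix}. Each of the sums therefore has variance at most $C(T/w)w\mu\le Cw\lambda=o(\lambda^2)$. Chebyshev's inequality gives the result at any fixed fraction of $AT$. Uniformity follows because $\nu$ is nondecreasing and $\mu T/w\le\lambda$.
\end{proof}

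\subsection{Long loops and the Poisson process}

Let $M=AK$. For $1\le j\le M$, the $j$th \emph{core} is the path $\omega_j=X[(j-1)r+g,jr]$. By \eqref{mix}, the cores are within total variation distance $M2^{-2K}=o(1)$ of independent copies of $X[0,s_0]$. Let $H$ be the number of pairs of cores that meet. For $i<j$, let $I_{i,j}$ be the indicator of the event that $\omega_j$ meets $\LE(\omega_i)$.

\begin{Lemma}\label{good}
The random variables $H=H_n$ are tight, and with probability tending to one the following hold.
\begin{itemize}
\item[(a)] Every long loop $(u,v)$ in $[0,Mr]$ has $v-u>r$, and neither $u$ nor $v$ is within $2g$ of a multiple of $r$.
\item[(b)] Each core meets at most one other core, and the times at which it does so differ by less than $w$.
\end{itemize}
Moreover, $(I_{i,j})_{1\le i<j\le M}$ is within total variation distance $o(1)$ of a family of independent Poisson random variables with mean $p$.
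\end{Lemma}

\begin{proof}
By \eqref{loop}, the probability that (a) fails is at most
$$CMr^2/T^2+CM^2gr/T^2=O(1/K).$$

For the other claims we may assume that the cores are independent. Then $E[H]\le M^2E[q]\le C$. A given core meets two given others with probability at most $E[q^2]$. It meets one given other core in two nonadjacent windows of its own with probability at most $\frac32E[q^2]$, by \eqref{mix}. So (b) fails with probability at most $CM^3K^{-4}=O(1/K)$.

Each $I_{i,j}$ is independent of the collection of indicators that share no index with it. Theorem 2 of \cite{agg} therefore bounds the distance to independent Poisson variables by a constant times the sum of $E[I_\alpha]E[I_\beta]$ over pairs $\alpha,\beta$ that share an index, plus the sum of $E[I_\alpha I_\beta]$ over distinct such pairs. In the second sum one core must meet two others. The bound is thus at most $CM^3(p^2+E[q^2])=O(1/K)$.
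\end{proof}

\subsection{Comparing the trees}

Suppose that \eqref{merge} and properties (a) and (b) of Lemma \ref{good} hold. For each of the $H$ pairs $e=(i,j)$ of intersecting cores, with $i<j$, let $J_e$ and $J'_e$ be the smallest time intervals in cores $i$ and $j$ that contain their intersection times. These intervals have length less than $w$. They are at distance at least $2g$ from each other and from the multiples of $r$. Every long loop in $[0,Mr]$ starts in some $J_e$ and ends in the corresponding $J'_e$.

Call $e$ \emph{active} if a vertex $X_s$ with $s\in\Sigma\cap J_e$ is visited during $J'_e$. In that case let $y_e$ be the time of the first such visit, and let $x_e=\min J_e$. We claim that
\begin{equation}\label{active}
e=(i,j)\text{ is active if and only if }I_{i,j}=1.
\end{equation}
Indeed, $\omega_i$ has no long loop. So $\LE(\omega_i)$ consists of the vertices $X_s$ with $s\in\Gamma((i-1)r+g)$ and $s\le ir-w$, followed by vertices of $X[ir-w,ir]$. By \eqref{merge}, these times $s$ agree with $\Sigma$ except within $2g$ of a multiple of $r$. By (a), the vertices visited within $2g$ of a multiple of $r$ take part in no long loop. This proves \eqref{active}.

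\begin{Lemma}\label{compare}
For $t\le Mr$, let $\Pi_t$ be the set of pairs $(\nu(x_e),\nu(y_e))$ with $e$ active and $y_e\le t$. The rooted Gromov--Hausdorff distance between $\T_t$ and $\tree(\nu(t),\Pi_t)$ is at most $Cw(H+1)$. The same bound holds for the difference between $Y_t$ and the distance from $0$ to the root in $\tree(\nu(t),\Pi_t)$.
\end{Lemma}

\begin{proof}
Let $\phi_t(s)$ be one more than the time of the last visit to $X_s$ in $[0,t]$. The route from $X_s$ to the root of $\T_t$ is obtained by iterating $\phi_t$. Once the time exceeds $t-w$, at most $w$ steps remain. For $s\le t-w$ we have $\phi_t(s)=\phi(s)$, unless $s\in J_e$ for some $e$ and $X_s$ is visited during $J'_e\cap[0,t]$. In that case $\phi_t(s)-1\in J'_e$, and we say that the route \emph{jumps}.

Call $s\in\Sigma\cap[0,t]$ \emph{clean} if it is more than $10w$ from $t$ and from all the intervals $J_e$ and $J'_e$. At most $Cw(H+1)$ times in $\Sigma\cap[0,t]$ are not clean. Times increase along a route, so it jumps at most $H$ times. By \eqref{merge}, any stretch without jumps is on the spine after $5w$ steps. It follows that every vertex of $\T_t$ is within distance $Cw(H+1)$ of the root or of a vertex $X_s$ with $s$ clean. Likewise, every point of $\tree(\nu(t),\Pi_t)$ is within distance $Cw(H+1)$ of the root or of a point $\nu(s)$ with $s$ clean.

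Consider the route from a clean time. It moves through consecutive elements of $\Sigma$, and it passes every $J'_e$ without leaving $\Sigma$. It also passes $J_e$, unless $e$ is active and $y_e\le t$. In that case it jumps at the first $s\in\Sigma\cap J_e$ whose vertex has been revisited. This $s$ is the same for all routes that arrive along the spine from before $J_e$. By \eqref{merge}, the route then rejoins $\Sigma$ at a time within $7w$ of $y_e$, unless it first comes within $w$ of time $t$.

The route from $\nu(s)$ in $\tree(\nu(t),\Pi_t)$ behaves in the same way, passing directly from $\nu(x_e)$ to $\nu(y_e)$. So the two routes cover the same clean times in the same order. Their lengths differ by at most $Cw$ at each $J_e$, at each $J'_e$, and at the root. Up to the same errors, two routes from clean times merge at the same place in both trees. Hence the correspondence which matches $X_s$ with $\nu(s)$ for clean $s$, and the root with the root, changes distances by at most $Cw(H+1)$. This proves the first claim. The second follows because $0$ is clean when $t>10w$.
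\end{proof}

Now define
$$a=r/\sqrt p,\qquad b=\mu a/w.$$
By Lemma \ref{intersect}, $a/T$ is bounded away from zero and infinity.

\begin{Prop}\label{stationary}
If $\tau=o(\lambda)$, then $b/\lambda$ and $\ell/\lambda$ are bounded away from zero and infinity, and the convergence in Theorem \ref{main} holds for $X_0\sim\pi$.
\end{Prop}

\begin{proof}
Let $\Pi^n$ be the set of pairs $(x_e/a,y_e/a)$ with $e$ active. For $e=(i,j)$, the coordinates of this pair are within $\sqrt p$ of $i\sqrt p$ and $j\sqrt p$. Also, $Mr/a\ge cA$ with $c$ independent of $A$. By \eqref{active} and Lemma \ref{good}, on $\{0<x<y<cA\}$ the set $\Pi^n$ converges in distribution to the Poisson process $\Pi$ of unit intensity.

Suppose the coordinates of a finite configuration are moved slightly, without changing their order. A piecewise linear time change matches the old and new coordinates. After this time change, the two trees at any time are glued in the same way from segments of nearly equal lengths. So the map from configurations to tree-valued paths is continuous at almost every realization of $\Pi$. Thus $\tree(\cdot,\Pi^n)\to_d\mathcal R$ in the Skorohod topology, jointly with the distance from $0$ to the root.

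The trees in Lemma \ref{compare} are made of at most $2H+1$ segments, and $H$ is tight. By Lemma \ref{lln}, replacing $\nu(t)$ by $\mu t/w$ changes each segment length by $o(\lambda)$ in probability. Since $w=o(\lambda)$, we conclude that
$$\sup_{t\le cA}\,d_{GH}\Big(\lambda^{-1}\T_{\lfloor at\rfloor},\ \frac b\lambda\,\tree(t,\Pi^n)\Big)\to0$$
in probability. The corresponding statement holds for $Y_{\lfloor at\rfloor}$. Here $A$ is arbitrary, so it remains only to compare the scales.

The ratio $b/\lambda$ is bounded. Take a subsequence along which $b/\lambda\to\theta$ and $T/a\to u\in(0,\infty)$. Then $Y_{\lfloor T\rfloor}/\lambda\to_d\theta R(u)$. If $\theta=0$, then both $\ell$ and $\mu T/w$ are $o(\lambda)$, contrary to the definition of $\lambda$. Hence $\theta>0$. Since $R(u)>0$ almost surely, $\ell/\lambda$ is also bounded away from zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
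Condition \eqref{H2} implies $\tau=o(\lambda)$, so Proposition \ref{stationary} proves the theorem when $X_0\sim\pi$. For other initial states, choose integers $h$ with $\tau=o(h)$ and $h=o(\ell)$. Then $h=o(a)$, because $\ell\le T$. By the bound on $P^h$ behind \eqref{mix}, $X[h,\infty)$ is within total variation distance $o(1)$ of a stationary chain. For $t\ge h$, the tree $\T(X[h,t])$ is a subtree of $\T_t$ with the same root, and $\T_t$ has at most $h$ further vertices. For $t<h$, the tree $\T_t$ has at most $h$ vertices. These errors and the time shift by $h$ vanish after rescaling.
\end{proof}

\section{Checking the conditions}\label{casesec}

\subsection{Cases 1 and 2}

Both cases follow from one criterion.

\begin{Lemma}\label{criterion}
Let $\Lambda=\tau T\pi_*$. If $\Lambda\to0$, then \eqref{H1} and \eqref{H2} hold.
\end{Lemma}

\begin{proof}
A window meets any given set of at most $\tau$ states with probability at most $\tau^2\pi_*$. So $p_3\le\tau^2\pi_*p_2=\Lambda p_2^{3/2}$, which gives \eqref{H1}. We may take $K=\lfloor\Lambda^{-1/3}\rfloor$ in section \ref{rgrgsec}.

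Let $F$ be the event that $X[0,s_0]$ has a long loop or that some multiple of $w$ in $[0,s_0]$ is not regular. Then $P(F)\to0$ by \eqref{loop} and Lemma \ref{regular}. Outside $F$, the path $\LE(X[0,s_0])$ has at most $\sum_{0\le i\le s_0/w}\xi_i+Cw$ vertices. Using Lemma \ref{intersect}, \eqref{CS}, and a union bound, we get
$$cK^{-2}\le P\big(F^c\cap\{Z[0,s_0]\text{ meets }\LE(X[0,s_0])\}\big)\le(s_0+1)\pi_*\Big(\frac{\mu s_0}{w}+Cw\Big).$$
Since $s_0\sim T/K$, this gives $\mu T/w\ge c\tau/\Lambda-CK\tau$. Hence $\tau=o(\lambda)$, and Proposition \ref{stationary} shows that $\tau=o(\ell)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cases} in cases 1 and 2]
Two independent windows start at the same state with probability $\|\pi\|_2^2$. So $T\le\tau/\|\pi\|_2$ and $\Lambda\le\tau^2\pi_*/\|\pi\|_2$. Together with $\|\pi\|_2\ge N^{-1/2}$, this settles case 1.

In case 2, let $J$ count the pairs $(u,v)\in[0,\tau-1]^2$ with $X_u=Z_v$. Then $E[J]\ge\tau^2/N$. Suppose $|u-u'|=i$ and $|v-v'|=j$. By reversibility,
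\begin{align*}
P(X_u=Z_v,\ X_{u'}=Z_{v'})&=\sum_{x,y}\pi(x)\pi(y)P^i(x,y)P^j(y,x)\\
&\le\pi_*\sum_x\pi(x)P^{i+j}(x,x).
\end{align*}
Thus $E[J^2]\le4\tau^2\pi_*B$. The bound $p_2\ge E[J]^2/E[J^2]$ now gives $T^2\le4N^2\pi_*B$. Therefore $\Lambda^2\le C\tau^2B/N\to0$.
\end{proof}

\subsection{The four-dimensional torus}

Here $\Lambda$ does not tend to zero, and we check the two conditions directly. We use three facts from \cite{sch09}. First, $\tau$ has order $n^2$. Second, $p_2$ has order $1/\log n$, by Propositions 2.8 and 2.9 there. Third, with $G_n(x)=\sum_{t=0}^nP^t(0,x)$, Lemma 2.7 there gives constants $C_1$ and $C_2$ such that
\begin{equation}\label{green}
P\Big(\sum_{t=0}^nG_n(X_t-X_0)\le C_1\log n\Big)\le\frac{C_2}{\log n}.
\end{equation}
The bound on $p_3$ below adapts the proof of Proposition 2.8 of \cite{sch09}, which follows an argument of Lawler \cite{law91}.

\begin{proof}[Proof of Corollary \ref{cases} in case 3]
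The time $T$ has order $n^2(\log n)^{1/2}$. Theorem 1.1 of \cite{sch08} states that $(Y_t)$ converges to the Rayleigh process when time is scaled by a quantity of this order and length by a quantity of order $n^2(\log n)^{1/6}$. So $\ell$ has order $n^2(\log n)^{1/6}$, and \eqref{H2} holds.

Call $u\in[0,\tau-1]$ \emph{bad} if $\sum_{t=0}^nG_n(X_{u+t}-X_u)\le C_1\log n$, and let $Q$ be the number of bad times. The events that $u$ and $u'$ are bad are independent when $|u-u'|\ge n$. By \eqref{green},
$$E[Q^2]\le(C_2\tau/\log n)^2+2n\tau.$$

Condition on $X$. The probability that $Z[0,\tau-1]$ visits some $X_u$ with $u$ bad is at most $\tau Q/n^4$. The expected number of pairs $(u,v)\in[0,\tau+n]^2$ with $X_u=Z_v$ is $(\tau+n+1)^2/n^4\le C$. Given that $Z[0,\tau-1]$ visits some $X_u$ with $u<\tau$ not bad, this expectation is at least $C_1\log n$, by the strong Markov property at the first such visit. That event therefore has probability at most $C/\log n$. Hence
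$$\kappa(W_0)\le\frac{CQ}{n^2}+\frac{C}{\log n}.$$
It follows that $p_3=E[\kappa(W_0)^2]\le C/(\log n)^2=o(p_2^{3/2})$, which is \eqref{H1}.
\end{proof}

\end{document}
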